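\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.8cm]{geometry}
\def\C{\mathbb{C}}\def\Q{\mathbb{Q}}\def\Z{\mathbb{Z}}\def\F{\mathbb{F}}
\def\cO{\mathcal{O}}\def\m{\mathfrak{m}}\def\dd{\mathbf{d}}
\def\Lalg{L^{\mathrm{alg}}}
\DeclareMathOperator{\im}{Im}\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Sym}{Sym}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\newtheorem{defi}{Definition}[subsection]
\newtheorem{theo}[defi]{Theorem}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{propdef}[defi]{Proposition-Definition}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{cor}[defi]{Corollary}
\title[Congruences for Picard modular forms]{Harder's congruences for Picard modular forms over the Eisenstein integers.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
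\begin{abstract}
We show that a large prime dividing a critical value of a Hecke $L$-function of $\Q(\sqrt{-3})$ is the modulus of a congruence between an Eisenstein series and a Picard cusp form of the same weight $(j,k)$ and of level $\sqrt{-3}$, as soon as $k\geq4$. The prime may be split or inert, and no auxiliary non-vanishing is assumed. This proves, in all weights except $k=3$, a conjecture of Harder stated and tested by Bergstr\"om and van der Geer. We also bound the index of the Eisenstein ideal from below by the full $L$-value.
\end{abstract}
\maketitle

\section{Introduction.}
Fix $\rho=e^{2\pi i/3}$, $\delta=\sqrt{-3}=2\rho+1$, $\cO=\Z[\rho]$ and $K=\Q(\rho)$. Consider the lattice $\Lambda=\cO^3$ with the hermitian form
$$h(x,y)=x_1\bar y_2+x_2\bar y_1+x_3\bar y_3$$
of signature $(2,1)$. Let $\Gamma[a]$ be the group of isometries of $\Lambda$ congruent to $1$ modulo $a$, and put $\Gamma=\Gamma[\delta]$. For $j\geq0$ and $k\equiv j\bmod 3$, we write $M_{j,k}\supset S_{j,k}$ for the spaces of Picard modular forms and cusp forms of weight $(j,k)$ on $\Gamma$ with character $\det^j$ (see \S\ref{picard}).

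To a prime $\nu\equiv1\bmod3$ of $\cO$ with prime norm $p$ is attached a Hecke operator $\mathrm T_\nu$. When $k\geq4$, the space $M_{j,k}$ contains an Eisenstein series $E$, whose eigenvalue is
\begin{equation}\label{eig}
\lambda_E(\mathrm T_\nu)=(p^{k-2}+1)\,\nu^{j+1}+\bar\nu^{\,j+k-1}.
\end{equation}
Let $\psi$ be the Hecke character of $K$ with $\psi(x\cO)=x$ for $x\equiv1\bmod3$. Throughout, we set
$$m=k+2j,\qquad n=k+j,\qquad L(\psi^m,s)=\sum_{x\equiv1\bmod3}x^m|x|^{-2s}.$$
Let $Q(m,n)$ be the value at $s=n-1$ of $(2\pi)^{-s}\Gamma(s)L(\psi^m,s)$, divided by its value at $s=n$.

The conjecture that concerns us comes from Harder's work on the Eisenstein cohomology of $\mathrm{GU}(2,1)$ \cite{Ha}. Bergstr\"om and van der Geer state it under his name in the section ``Congruences of Harder type'' of \cite{BG}, with the indices $(a,b)=(k-3,j)$. It predicts that, \emph{if a prime $\ell>m$ divides the denominator of $Q(m,n)$, then some cuspidal eigenform of weight $(j,k)$ has eigenvalues congruent to \eqref{eig} modulo a prime above $\ell$}. They support it by examples obtained from point counts over finite fields.

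The constant term of $E$ is essentially $L(\psi^m,n)$, so one wants to argue as Ribet does for $\mathrm{GL}_2$ \cite{Ri}. The obstacle is that $E$ might vanish altogether modulo $\ell$: its Fourier--Jacobi coefficients involve products of other $L$-values with periods of theta functions \cite{MS}. For ordinary primes, which here means split primes, Hsieh \cite{Hs} overcame this for $\ell$-adic families of Eisenstein series on $\mathrm U(2,1)$, with auxiliary local data chosen in view of Iwasawa's main conjecture. He relies on non-vanishing theorems of the type proved by Hida \cite{Hi}. In scalar weight, Finis \cite{Fi2} computed the Fourier--Jacobi coefficients of Kudla's lift \cite{Ku} and studied its reduction modulo $\ell$. The conjecture, however, prescribes the level, and it allows inert primes and all vector-valued weights.

Our aim is the following theorem.

\begin{theo}\label{thA}
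Harder's conjecture holds for all $k\geq4$. More precisely, if $\ell>m$ divides the denominator of $Q(m,n)$, then there is an eigenform in $S_{j,k}$ whose eigenvalues are congruent to those of $E$, modulo a prime above $\ell$, for all the Hecke operators away from $3\ell$.
\end{theo}

We deduce it from a statement which also takes the powers of $\ell$ into account. Let $R\subset\overline\Q\subset\C$ be a valuation ring of $\overline\Q$ above $\ell$, let $\mathcal H$ be the Hecke algebra away from $3\ell$ with coefficients in $R$, and let $\Omega\cO$ be the period lattice of $dx/y$ on the curve $C:y^2=4x^3-4$. By Damerell's theorem, the number
$$\Lalg=(2\pi i)^j\,\Omega^{-m}L(\psi^m,n)$$
is algebraic.

\begin{theo}\label{thB}
Let $k\geq4$ and $\ell>m$. If $T\in\mathcal H$ annihilates $S_{j,k}$, then $\lambda_E(T)\in\Lalg R$.
\end{theo}

The weight $k=3$, which is the case $a=0$ of \cite{BG}, is not treated here: both the construction of $E$ and the vanishing theorem that we use require $k\geq4$. We also say nothing about the Hecke operators at $\ell$.

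In \S\ref{prelim}, we set up the integral structures. The possibility of lifting constant terms over $R$ comes from a theorem of Lan and Suh \cite{LS}.

In \S\ref{FJ}, we compute the Fourier--Jacobi coefficient of $E$ of index $N=25^\kappa$. The formula is of the same kind as those of Kudla and Finis. It is a sum over the sublattices of index $N$ of $\delta^{-1}\cO$, and we recognize in it a convolution on the group of elements of norm $1$ in $\cO/N$. One factor consists of values of an elliptic Eisenstein series, the other of derivatives of theta functions.

In \S\ref{nonvan}, we prove that this convolution is non-zero modulo $\ell$ for some $\kappa$. The theta factor is non-zero at every relevant character. For this we pass to Galois conjugates, an idea of Washington \cite{Wa} which Finis \cite{Fi3} used for theta functions, and we are reduced to the Riemann--Roch theorem. The Eisenstein factor is non-zero at some character, because paths of $5$-neighbours reach enough elliptic curves modulo $\ell$. This is an elementary form of the arguments of Hida \cite{Hi} and Vatsal \cite{Va}. The two theorems are deduced in \S\ref{appl}.

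\section{Preliminary results and notation.}\label{prelim}
From now on $k\geq4$, $j\equiv k\bmod3$ and $\ell>m$. Thus $3\mid m$ and $\ell\geq7$. We write $\m$ for the maximal ideal of $R$, and $\F=R/\m$, which is an algebraic closure of $\F_\ell$. All levels are prime to $\ell$. We put
$$e(x)=e^{2\pi ix},\qquad \varpi=\frac{\Omega}{2\pi i},\qquad \omega=-\frac12+\frac\delta6,\qquad\langle x,y\rangle=\frac{x\bar y-\bar xy}{\delta}.$$
We have $\delta^{-1}\cO=\Z\omega+\Z$, $\cO=3\Z\omega+\Z$ and $\delta\cO=3\Z\omega+3\Z$. For $x,y\in\cO$, the number $\langle x,y\rangle$ is an integer of the same parity as $\Tr(x\bar y)$.

\subsection{Elliptic modular forms at CM points.}\label{ell}
We use the algebraic theory of modular forms \cite{Ka} as follows. Let $f$ have weight $w$ and $q$-expansion in $R$, and let $\sigma\in K$ be a point of the upper half-plane with $\Z_{(\ell)}\sigma+\Z_{(\ell)}=\cO_{(\ell)}$. Then $\varpi^{-w}f(\sigma)\in R$, and its reduction is the value of $f\bmod\m$ on the reduction of $\C/\Omega(\Z\sigma+\Z)$. For $f=\Delta$ it is a unit.

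\begin{lem}\label{intL}
Let $s\leq m$ be an integer such that $w=2s-m$ satisfies $2\leq w<\ell-1$. Then $(2\pi i)^{m-s}\Omega^{-m}L(\psi^m,s)\in R$. If $m$ is even, this remains true after restoring the Euler factor at $\delta$.
\end{lem}
\begin{proof}
Let $G=(2\pi i)^{-w}\sum(c\sigma+d)^{-w}$, the sum being over $(c,d)\equiv(0,1)\bmod3$, or over all non-zero pairs for the last assertion. For $w=2$ we use Hecke's summation. Since $w<\ell-1$, the function $G$ lies in the ring generated by the forms on $\Gamma_1(3)$ over $R$ and by the non-holomorphic series $E_2^*$. This ring is stable under the Maass--Shimura operator $\partial$, by the formulas of Serre and Ramanujan, and $E_2^*(\omega)=0$. Hence $\varpi^{-m}\partial^{m-s}G(\omega)\in R$. We conclude with the formula
$$\partial^{r}(c\sigma+d)^{-w}=\frac{w(w+1)\cdots(w+r-1)}{(-4\pi\im\sigma)^r}\,\frac{(c\bar\sigma+d)^r}{(c\sigma+d)^{w+r}}.\qedhere$$
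\end{proof}

\subsection{Theta functions.}\label{theta}
\begin{defi}[Theta functions of degree $N$]
Let $N\geq1$ be odd. For $x\in\C$ and $\theta$ an entire function, put
$$A_x\theta(z)=e\bigl(-N(z+x/2)\bar x/\delta\bigr)\,\theta(z+x).$$
We denote by $\Theta_N$ the space of those $\theta$ with $A_x\theta=(-1)^{|x|^2}\theta$ for all $x\in\cO$.
\end{defi}
We have $A_xA_y=e(-N\langle x,y\rangle/2)A_{x+y}$. So the operators $H(y)=A_{2y/N}$, for $y\in\cO/N$, are well defined on $\Theta_N$, and
\begin{equation}\label{heis}
H(y)H(y')=e(-2\langle y,y'\rangle/N)\,H(y+y').
\end{equation}
The line $\Theta_1$ is spanned by $\vartheta(z)$, the value at $\Omega z$ of the Weierstrass sigma function of $\Omega\cO$. Hence $\Theta_N=\vartheta^N\cdot H^0(C_\C,\cO_C(N[0]))$. The model of $C$ over $R$ defines a lattice $\Theta_N(R)$ of rank $N$, with reduction $\Theta_N(\F)$. Let $\Phi$ be the semilinear map of $\Theta_N(\F)$ induced by the automorphism $x\mapsto x^{\ell^2}$ of $\F$.

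Suppose now that $N=M^2>1$, with $M\in\Z$ odd and prime to $\ell$. We put
$$\theta_0(z)=\vartheta(Mz),\qquad\theta_y=H(y)\theta_0,\qquad\dd(\theta)=\frac{\theta^{(j)}(0)}{j!\,\Omega^j}.$$

\begin{prop}\label{thetaprop}
\begin{enumerate}
\item[$(i)$] The $H(y)$ preserve $\Theta_N(R)$. The $\theta_y$, for $y$ in a system of representatives modulo $M$, form a basis of it, and for $x\in\cO$ we have
$$\theta_{y+Mx}=e(2\langle y,x\rangle/M)\,\theta_y,\qquad H(Mx)\theta_y=e(4\langle y,x\rangle/M)\,\theta_y.$$
\item[$(ii)$] An element $\theta\in\Theta_N$ lies in $\Theta_N(R)$ if and only if $(H(y)\theta)(0)\in R$ for all $y$.
\item[$(iii)$] There is $\beta\in(\cO/N)^\times$ such that $\Phi\theta_y=\theta_{\beta y}$ in $\Theta_N(\F)$ for all $y$.
\item[$(iv)$] We have $\dd(\Theta_N(R))\subset R$. On $\Theta_N(\F)$ we have $\dd(\Phi\theta)=\dd(\theta)^{\ell^2}$, and $\dd(\theta)\neq0$ if the section $\theta$ vanishes at the origin to order exactly $j$.
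\end{enumerate}
\end{prop}
\begin{proof}
$(i)$ The operator $H(y)$ lifts to $\cO_C(N[0])$ the translation by an $N$-torsion point. Such a translation has a lift over $R$, from which $H(y)$ differs by a scalar. This scalar is a unit because $H(y)^N=1$. Up to sign, $\theta_0/\vartheta^N$ is the $M$-th division polynomial, so $\theta_0$ is integral, non-zero modulo $\m$, and fixed by $\Phi$. The functional equation of $\vartheta$ gives $H(Mx)\theta_0=\theta_0$, and the two formulas follow from \eqref{heis}. Thus the $\theta_y$ are $N$ eigenvectors for characters which are distinct modulo $\m$, and they form a basis.

$(ii)$ These $N^2$ linear forms are integral. They span the dual of $\Theta_N(\F)$, because a non-zero section has only $N$ zeros.

$(iii)$ Let $\iota\theta(z)=\theta(-z)$. As $N$ is odd, $H(y)$ is the only lift of its translation which satisfies $H(y)^N=1$ and $\iota H(y)\iota=H(y)^{-1}$, also over $\F$. The endomorphisms $\cO$ of $C$ are defined over $\F_{\ell^2}$, so Frobenius acts on $C[N]$ by some $\beta\in(\cO/N)^\times$. Therefore $\Phi H(y)\Phi^{-1}=H(\beta y)$.

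$(iv)$ Let $t=-2x/y$ be the usual parameter at the origin. Since $j+1<\ell$, the series $\Omega z/t$ and $\vartheta/t$ are units of $\Z_{(\ell)}[t]/(t^{j+1})$. Write $\theta=(\vartheta/t)^N\cdot t^Ng$, where $t^Ng$ is the local expression of the section $\theta$. The three assertions follow.
\end{proof}

By $(i)$, the $H(y)$ act irreducibly on $\Theta_N$.

\begin{propdef}[The Weil representation]\label{weil}
Let $M=(-5)^\kappa$ with $\kappa\geq1$. Let $U$ be the group of elements of norm $1$ in $\cO/N$, and $U^i$ the subgroup of those congruent to $1$ modulo $5^i$. A character of $U$ is called primitive if it is non-trivial on $U^{2\kappa-1}$. The formula $W(u)\theta_y=\theta_{uy}$ defines a representation of $U$ on $\Theta_N(R)$, with
$$W(u)H(y)=H(uy)W(u),\qquad\dd\circ W(\zeta)=\zeta^{1-j}\dd\quad(\zeta\in\mu_6).$$
Let $\Theta_N^{\mathrm{prim}}$ be the span of the $\theta_y$ with $y$ prime to $5$. Then $\Theta_N^{\mathrm{prim}}(\F)$ is the sum of the primitive characters $U\to\F^\times$, each occurring once.
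\end{propdef}
\begin{proof}
The form $\langle\,,\rangle$ is $U$-invariant modulo $N$, so $W$ is well defined and satisfies the first relation. The second one follows from $\theta_y(\zeta z)=\zeta\theta_{\zeta^{-1}y}(z)$. Since $5$ is inert, $U=\mu_6\times U^1$ with $U^1$ cyclic of order $5^{2\kappa-1}$. The element $1+M\delta c$ of $U^\kappa$ acts on $\theta_y$ by $e(-4c|y|^2/M)$. Moreover $U/U^\kappa$ permutes simply transitively the classes $y\bmod M$ of a given invertible norm. So $\Theta_N^{\mathrm{prim}}$ is the sum of the representations induced by the faithful characters of $U^\kappa$.
\end{proof}

\subsection{Picard modular forms and their integral structure.}\label{picard}
\begin{defi}[Picard modular forms]
Consider the pairs $(P,\xi)$, where $P\in\C^3$ satisfies $h(P,P)<0$ and $\xi$ is a linear form on $\C^3$ with $\xi(P)=0$. For a similitude $g$ of $h$, put $(F|g)(P,\xi)=F(gP,\xi\circ g^{-1})$. The space $M_{j,k}$ consists of the holomorphic $\Gamma$-invariant functions $F(P,\xi)$ which are homogeneous of degree $-n$ in $P$ and are homogeneous polynomials of degree $j$ in $\xi$.
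\end{defi}
This is the space $M_{j,k}(\Gamma[\sqrt{-3}],\det^j)$ of \cite{BG,CG}. The algebra $\mathcal H$ is spanned by the operators $F\mapsto\sum_{g'\in\Gamma\backslash\Gamma g\Gamma}F|g'$, where $g$ is a rational similitude which preserves $\Lambda\otimes\Z_3$ and $\Lambda\otimes\Z_\ell$ and is congruent to $1$ modulo $\delta$. It is commutative, and the $g'$ also represent the cosets in $\Gamma[1]g\Gamma[1]$ (see \cite{Fi1,CG}). The operator $\mathrm T_\nu$ of \cite{CG} is $(p\nu)^{j+1}p^{k-3}$ times the one attached to $g=\mathrm{diag}(1,p,\nu)$. We also recall that $\Gamma[1]$ has a single cusp \cite[\S2.1]{BG}, so that it is transitive on the primitive isotropic vectors of $\Lambda$.

To $P$ is attached the abelian threefold $\mathcal A_P=\C^3/\Lambda$ whose holomorphic differentials are spanned by the forms $\xi$ as above and by $h(P,\cdot)$. They give the two $\cO$-eigenbundles $\mathcal U$ and $\mathcal L$ of the Hodge bundle, of ranks $2$ and $1$. A Picard modular form is thus a section of
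$$\mathcal E=\Sym^j(\mathcal U^\vee)\otimes\mathcal L^n.$$
The moduli interpretation gives $\Gamma[3]\backslash\{\C P\}$ a smooth model $X$ over $R$. It has a smooth projective toroidal compactification $\overline X$, whose boundary $D$ is a disjoint union of elliptic curves, and the universal abelian scheme extends to a semi-abelian scheme over $\overline X$ \cite{La}. This extends $\mathcal U$, $\mathcal L$ and $\mathcal E$, and $\Omega^1(\log D)\simeq\mathcal U\otimes\mathcal L$. Cusp forms are the forms which vanish on $D$. We put
$$M_{j,k}(R)=H^0(\overline X,\mathcal E)^\Gamma.$$
It is a lattice in $M_{j,k}$, and integrality can be tested on $X$. A rational similitude $g$ preserving $\Lambda\otimes\Z_\ell$ induces a prime-to-$\ell$ quasi-isogeny $\mathcal A_P\to\mathcal A_{gP}$. So if $F$ is integral, then $F|g$ is integral at some higher level. In particular $\mathcal H$ preserves $M_{j,k}(R)$.

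\begin{prop}[Lan--Suh]\label{lift}
The restriction $H^0(\overline X,\mathcal E)\to H^0(D,\mathcal E)$ is surjective.
\end{prop}
\begin{proof}
We use the following case of \cite[Theorem 8.13]{LS}: if $a+b>0$ and $\ell>\max(3,2j+2)$, then
$$H^i\bigl(\overline X,\ \Omega^2\otimes\Sym^j\mathcal U\otimes\mathcal L^a\otimes(\det\mathcal U)^b\bigr)=0\quad\text{for }i>0.$$
In the terms of \cite{LS}, the pair $(a,b)$ is the positive parallel weight and the Weyl element has maximal length. The weight $\mu$ is that of the $j$-th symmetric power of the rank $3$ summand of $H^1_{\mathrm{dR}}$ containing $\mathcal U$, normalized to have last entry $0$, so that $|\mu|_{\mathrm{re}}\leq2j+2$. The sheaf $\mathcal E(-D)$ is of this form, with $(a,b)=(n-2,-j-1)$ and $a+b=k-3>0$.
\end{proof}

For the Fourier--Jacobi expansion at the cusp $e_1=(1,0,0)$, we use the coordinates
$$P_{\tau,z}=(\delta\tau,1,z),\qquad\xi_z(v)=v_3-zv_2,\qquad F(P_{\tau,z},\xi_z)=\sum_{N\geq0}F_N(z)\,e(N\tau).$$

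\begin{lem}\label{intFJ}
If $F\in M_{j,k}(R)$, $x\in\cO_{(\ell)}$ and $N$ is odd, then $(2\pi i)^{-n}\Omega^j(A_xF_N)(0)\in R$.
\end{lem}
\begin{proof}
The isometry $g(v)=(v_1-\bar xv_3-|x|^2v_2/2,\ v_2,\ v_3+xv_2)$ preserves $\Lambda\otimes\Z_\ell$, and
$$(F|g)(2\pi iP_{\tau,0},\Omega\xi_0)=(2\pi i)^{-n}\Omega^j\sum_{N}e\bigl(-N|x|^2/2\delta\bigr)F_N(x)\,e(N\tau).$$
The threefold $\mathcal A_{P_{\tau,0}}$ is $3$-isogenous to $\bigl(\cO\otimes_\Z\C/(\Z\tau+\Z)\bigr)\times C$. Under this isogeny $\Omega\xi_0$ is the differential $dx/y$ of $C$, and $2\pi i\,h(P_{\tau,0},\cdot)$ is a unit multiple of the generator of $\mathcal L$ given by the canonical differential of the Tate curve. So the left-hand side is the $q$-expansion of the pull-back of $F|g$ to a modular curve over $R$.
\end{proof}

\section{Computation of the Fourier--Jacobi coefficients of $E$.}\label{FJ}
\subsection{The Eisenstein series.}
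Let $I$ be the set of $v\in\Lambda$ with $h(v,v)=0$ and $v_2\equiv1\bmod\delta$. It is stable under $\Gamma$. For isotropic $v$ we have $|h(P,v)|\asymp\|v\|$, and there are $O(Y^4)$ such vectors with $\|v\|\leq Y$. So the series
$$E_\varepsilon(P,\xi)=\sum_{v\in I}\frac{\xi(v)^j}{h(P,v)^{n}}\left(\frac{|h(P,P)|}{|h(P,v)|^2}\right)^{\varepsilon}$$
converges absolutely for $k+2\varepsilon>4$.

\begin{propdef}[The Eisenstein series]\label{eis}
The limit $E=\lim_{\varepsilon\to0^+}E_\varepsilon$ exists locally uniformly and lies in $M_{j,k}$. For $\gamma\in\Gamma[1]$, the constant term of $E|\gamma$ at $e_1$ is $0$ or $\pm3L(\psi^m,n)\,\xi(e_1)^j/h(P,e_1)^n$. The form $E$ is an eigenform of $\mathcal H$, with eigenvalues $\lambda_E:\mathcal H\to R$ satisfying \eqref{eig}.
\end{propdef}
\begin{proof}
For $k\geq5$ we may take $\varepsilon=0$. The constant term is then the contribution of the vectors in $\cO e_1$, and $\sum_{x\equiv1\bmod\delta}x^j\bar x^{-n}=3L(\psi^m,n)$.

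For $k=4$ we use Hecke's argument and the general theory of Eisenstein series \cite[ch.~IV]{MW}: they continue meromorphically, and they are regular wherever their constant terms are. Here the constant terms contain a second summand, given by the intertwining integral. Its local factors at $3$ and $\infty$ converge absolutely near $\varepsilon=0$. Its other factors, multiplied by the normalization $L(\psi^m,n+\varepsilon)$, give
$$L(\psi^m,n-1+\varepsilon)\,L(\chi_{-3},2+2\varepsilon)/L(\chi_{-3},3+2\varepsilon),$$
which is regular at $0$. So $E_\varepsilon$ is regular at $0$, and so is every Eisenstein series obtained from it by changing the archimedean vector. Now $\bar\partial E_\varepsilon$ is $\varepsilon$ times a series of this kind, so $E$ is holomorphic. The second summand vanishes at $\varepsilon=0$: the integral over the centre of the real unipotent group is a combination of the integrals $\int_{\mathbb R}(x+iy)^{-a}dx=0$, with $k\leq a\leq n$.

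For a double coset $\Gamma g\Gamma$, the set of lattices $g'^{-1}\Lambda$ is stable under $\Gamma[1]$. On isotropic vectors, the sum of their characteristic functions is therefore an integral combination of the characteristic functions of lattices $\alpha\Lambda$, with $\alpha\in K^\times$ prime to $3\ell$ and $\alpha\equiv1\bmod\delta$. Replacing $\Lambda$ by $\alpha\Lambda$ multiplies $E$ by $\alpha^j\bar\alpha^{-n}\in R^\times$. So $E$ is an eigenform with eigenvalues in $R$.

For $\mathrm T_\nu$, the lattices $\Lambda'=pg'^{-1}\Lambda$ correspond to the $p^2+p+1$ planes of $\Lambda/\nu$. If $v$ is primitive and isotropic, then $\Lambda'\cap Kv=\alpha\cO v$, where $\alpha=1$ once, $\alpha=\bar\nu$ for $p$ planes, and $\alpha=p$ for $p^2$ planes. The eigenvalue is $\nu^{j+1}p^{k-2}(1+p\bar\nu^j\nu^{-n}+p^{2-k})$, which is \eqref{eig}.
\end{proof}

\subsection{A finite formula.}
Let a matrix $g=\mat abcd$ of determinant $N>0$ act on the quadruples $Z=(\sigma,z,w,\tau)$ by
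$$gZ=\bigl(g\sigma,\ Nz/J,\ Nw/J,\ N(\tau-czw/J)\bigr),\qquad J=J(g,\sigma)=c\sigma+d.$$
The classical transformation law of the theta series of the lattice $\cO$ says that
$$\mathcal T(Z)=e(\tau)\sum_{r\in\cO}e(|r|^2\sigma+\bar rz+rw)$$
satisfies $\mathcal T(\gamma Z)=J(\gamma,\sigma)\mathcal T(Z)$ for $\gamma\in\Gamma_1(3)$. Let $\Gamma_\infty=\mat1\Z01$ and
$$f(\sigma)=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma_1(3)}J(\gamma,\sigma)^{1-k}.$$
For $N\equiv1\bmod3$, let $\mathcal G_N$ be the set of matrices $g=\mat sb0t$ with $st=N$, $s\equiv t\equiv1\bmod3$, and $b$ taken modulo $t$. The integers $s,t$ may be negative.

\begin{prop}\label{finite}
For $N\equiv1\bmod3$, the function $\binom{-k}{j}E_N(z)$ is the coefficient of $w^j$ in
$$\frac{(-2\pi i)^kN^{k-1}}{\delta^k(k-1)!}\sum_{g\in\mathcal G_N}t^{-k}f(g\omega)\,B_g(z,w),$$
where
$$B_g(z,w)=e(-Nzw/\delta)\sum_{r\in\cO}e\bigl(|r|^2g\omega+s(\bar rz+rw)/\delta\bigr).$$
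\end{prop}
\begin{proof}
Suppose first $k\geq5$. Then $\binom{-k}jE(P_{\tau,z},\xi_z)$ is the coefficient of $w^j$ in $\sum_{v\in I}(h(P_{\tau,z},v)+w\xi_z(v))^{-k}$, for $w$ small. Write $\bar v_1/\delta=a\omega+b$, $\bar v_2=c\omega+d$ and $v_3=r$. Since $\omega-\bar\omega=-1/\delta$, the condition $v\in I$ reads
$$ad-bc=|r|^2,\qquad(c,d)\equiv(0,1)\bmod3.$$
With $Z=(\omega,z',w',\tau')=(\omega,z/\delta,w/\delta,\tau-zw/\delta)$, we find
$$\bigl(h(P_{\tau,z},v)+w\xi_z(v)\bigr)/\delta=(c\omega+d)\tau'+a\omega+b+\bar rz'+rw'-cz'w'.$$
There is a unique decomposition $\mat abcd=\mat{a'}{b'}0t\gamma$, with $t\equiv1\bmod3$ and $\gamma$ in a fixed system of representatives of $\Gamma_\infty\backslash\Gamma_1(3)$. If $\gamma Z=(\sigma_1,z_1,w_1,\tau_1)$, the expression above equals
$$J(\gamma,\omega)(X+b'),\qquad X=t\tau_1+|r|^2\sigma_1/t+\bar rz_1+rw_1.$$
Here $b'\in\Z$ is arbitrary, $t$ divides $|r|^2$, and $\im X$ has the sign of $t$. Put $C_k=(-2\pi i)^k/(k-1)!$. Lipschitz's formula gives
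$$\sum_{b'}(X+b')^{-k}=\mathrm{sgn}(t)\,C_k\sum_{s:\,st>0}s^{k-1}e(sX).$$
We detect the divisibility by $|t|^{-1}\sum_{b\bmod t}e(b|r|^2/t)$ and put $g=\mat sb0t\gamma$. The part of frequency $N=st$ in $\tau$ is then
\begin{equation}\label{unfold}
\delta^{-k}C_kN^{k-1}\sum_{g\in\Gamma_\infty\backslash\Delta_N}J(g,\omega)^{-k}\,\mathcal T(gZ),
\end{equation}
where $\Delta_N$ is the set of integral matrices of determinant $N$ with second row congruent to $(0,1)$ modulo $3$. Now $\Delta_N$ is the disjoint union of the cosets $\Gamma_1(3)g$ with $g\in\mathcal G_N$, and for these $g$ we have $\mathcal T(gZ)=B_g(z,w)e(N\tau)$. The transformation law of $\mathcal T$ gives the result.

For $k=4$ we make the same computation on $E_\varepsilon$, with $w=0$. We keep the factor $\xi_z(v)^j=(r-zv_2)^j$, which does not depend on $b'$. For $\im X>0$, the term of frequency $s>0$ in $\sum_{b'}(X+b')^{-n}|X+b'|^{-2\varepsilon}$ is
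$$\frac{(-i)^n(2\pi)^{n+2\varepsilon}}{\Gamma(n+\varepsilon)}\,e(sX)\int_0^\infty(s+u)^{n+\varepsilon-1}e^{-4\pi u\im X}\,\frac{u^{\varepsilon-1}du}{\Gamma(\varepsilon)},$$
and the case $\im X<0$ follows by changing signs. The measure $u^{\varepsilon-1}du/\Gamma(\varepsilon)$ tends to the Dirac mass at $0$. So each $g\in\Gamma_\infty\backslash\Delta_N$ contributes in the limit what \eqref{unfold} prescribes, and it remains to dominate the sum over $g$.

We have $2\sqrt3\,|\im X|=|t|\,(|h(P,P)|+|z-r/v_2|^2)$. For fixed $g$ and $u$, the sum over $r$ is therefore $O(e^{-cu})$, with $c>0$ depending only on $P$, times a theta series with characteristics
$$\sum_{r\in\cO}(r-r_0)^je\bigl(\sigma_u|r-r_0|^2+\Tr(rr_1)\bigr),\qquad\sigma_u=\re(g\omega)+i(1+2u/|s|)\im(g\omega).$$
Put $\mathrm{ht}(\sigma)=\max_{\gamma\in\mathrm{SL}_2(\Z)}\im\gamma\sigma$. By its transformation law, of weight $j+1$, this series is $O((\im\sigma_u)^{-(j+1)/2}\,\mathrm{ht}(\sigma_u)^{1/2})$, uniformly in $r_0,r_1\in\C$. For fixed $N$ we have $\im\sigma_u\gg|v_2|^{-2}$ and $\mathrm{ht}(\sigma_u)\ll1+u$. Taking into account the factor $J(\gamma,\omega)^{-n}$, we get the bound $O(|v_2|^{-3}(1+u)^{1/2}e^{-cu})$, and dominated convergence applies.
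\end{proof}

\subsection{The coefficient of index $25^\kappa$ as a convolution.}
From now on $M=(-5)^\kappa$ and $N=M^2$. For $g\in\mathcal G_N$, the integers $s$ and $t$ are then powers of $-5$. We call $g$ primitive if $\gcd(s,b,t)=1$. In that case we choose $b$ in its class so that $\alpha=s\omega+b$ is prime to $5$, and we put $u_g=\alpha/\bar\alpha\in U$.

Let $G(z,w)=e(-Nzw/\delta)$. Indicating the variable by a superscript, we have
$$A^z_xG=A^w_{\bar x}G=e\bigl(-N(\bar xz+xw+|x|^2/2)/\delta\bigr)\,G.$$
It follows that $B=\sum_{x\in\cO}(-1)^{|x|^2}A_x^wG$ lies in $\Theta_N\otimes\Theta_N$, and that
\begin{equation}\label{kernel}
(H(\bar y)\otimes1)B=(1\otimes H(y))B.
\end{equation}

\begin{lem}\label{Wg}
For $g\in\mathcal G_N$, put $\beta=b-s/2$ and $W_g=\sum_{y\in\cO/t}e(4\beta|y|^2/t)H(sy)$.
\begin{enumerate}
\item[$(i)$] We have $B_g=(1\otimes W_g)B$.
\item[$(ii)$] If $g$ is primitive, then $W_g=t\,W(u_g)$. Otherwise $W_g$ vanishes on $\Theta_N^{\mathrm{prim}}$.
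\item[$(iii)$] For $g=\mat M00M$ we have $B_g=c_0\,\theta_0\otimes\theta_0$, with $\varpi/c_0\in R$.
\end{enumerate}
\end{lem}
\begin{proof}
$(i)$ Since $\omega+1/2=-1/2\delta$, the term of index $r$ in $B_g$ is $e(\beta|r|^2/t)A^w_{-\bar r/t}G$. Write $-\bar r=2y+tx$, with $y$ modulo $t$ and $x\in\cO$. As $2\beta$ and $t$ are odd, this term equals $e(4\beta|y|^2/t)(-1)^{|x|^2}A^w_{2y/t}A^w_xG$.

$(ii)$ Suppose that $g$ is primitive. For $\eta\in\cO$ put $x=\delta\alpha\eta$ and $x'=\delta\bar\alpha\eta$. Then $x'-x=s\eta$, $x+x'=2\beta\delta\eta$ and $\langle x,\eta\rangle=2\beta|\eta|^2$. Using $\langle y,\delta\eta\rangle=-\Tr(y\bar\eta)$, we obtain
$$4\beta|y+\eta|^2-2\langle x,y+\eta\rangle=4\beta|y|^2-2\langle y,x'\rangle.$$
By \eqref{heis}, this gives $H(x)W_g=W_gH(x')$. So $W_g=cW(u_g)$ by Schur's lemma, and the coefficient of $\theta_0$ in $W_g\theta_0$ is
$$c=\sum_{y\in\cO/t,\ M\mid sy}e(4\beta|y|^2/t).$$
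If $q$ is a power of $-5$ and $a$ is prime to $q$, the Gauss sum $\sum_{y\in\cO/q}e(a|y|^2/q)$ equals $q$. Moreover $4\beta$ is prime to $5$ when $s\neq1$. If $M\mid s$, we get $c=t$. If $s\mid M$, we put $y=(M/s)y'$ and get $c=(M/s)^2s=t$.

If $5$ divides $s$, $b$ and $t$, the substitution $y\mapsto y+tx/5$ gives $W_g=W_gH(Nx/5)$ for all $x\in\cO$. But $H(Nx/5)\theta_y=e(4\langle y,x\rangle/5)\theta_y$, so $W_g\theta_y=0$ for $y$ prime to $5$.

$(iii)$ Let $B_1$ be the function $B$ for $N=1$. Then $B_g(z,w)=B_1(Mz,Mw)$, and $B_1=c_0\,\vartheta\otimes\vartheta$ for some $c_0$. Evaluating at $z=w=1/\delta$, we get
$$c_0\,(A_{1/\delta}\vartheta)(0)^2=\sum_{r\in\cO}\rho^{-\Tr r}e(|r|^2\omega)=\frac{\eta(\omega)^3}{\eta(3\omega)},$$
where $\eta$ is now Dedekind's function \cite{BBG}. The right-hand side lies in $\varpi R^\times$ by \S\ref{ell}. Proposition \ref{thetaprop} with $M=3$ shows that $(A_{1/\delta}\vartheta)(0)\in R$.
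\end{proof}

The lattices $\Z\alpha+\Z t$, for $g$ primitive, are the sublattices of $\delta^{-1}\cO$ with cyclic quotient of order $N$. Modulo $N$, such a lattice is the line $(\Z/N)\alpha$. By Hilbert's Theorem 90, $g\mapsto u_g$ is therefore a bijection from the primitive matrices onto $U$, and
\begin{equation}\label{lattice}
\Z\alpha+\Z t=\delta^{-1}\cO\cap\mathfrak L_{u_g},\qquad\text{where }\mathfrak L_u=\{x\in\cO[1/3]:x\equiv u\bar x\bmod N\}.
\end{equation}
We define a function $a$ on $U$, and a sum $S(y)$ for $y\in(\cO/N)^\times$, by
$$a(u_g)=(\varpi t)^{1-k}f(g\omega),\qquad S(y)=\sum_{u\in U}a(u)\,\dd(\theta_{uy}).$$
The value $L(\psi^m,n)$ is non-zero, as it is given by a convergent Euler product. So we may normalize $E$ by
$$E^*=\frac{(2\pi i)^k}{3L(\psi^m,n)}\,E.$$

\begin{prop}\label{conv}
If $c\in\C$ and $cE^*\in M_{j,k}(R)$, then $c\,S(y)\in\Lalg R$ for all $\kappa\geq1$ and $y\in(\cO/N)^\times$.
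\end{prop}
\begin{proof}
Consider the linear form on $\Theta_N$ given by
$$\varphi=\frac{c}{\Lalg\varpi^{k}}\sum_{g\in\mathcal G_N}t^{-k}f(g\omega)\,\dd\circ W_g.$$
Since $\ell>n$, Proposition \ref{finite} and Lemma \ref{Wg}$(i)$ show that $(1\otimes\varphi)B$ is a unit multiple of $(2\pi i)^{-n}\Omega^jcE^*_N$. By Lemma \ref{intFJ} and Proposition \ref{thetaprop}$(ii)$, it lies in $\Theta_N(R)$. By \eqref{kernel}, the same holds for $(1\otimes\varphi\circ Y)B$, for every $R$-linear combination $Y$ of the operators $H(\cdot)$. Take $Y=H(y)W_g$ with $g=\mat M00M$. Lemma \ref{Wg}$(iii)$ gives $c_0\varphi(\theta_y)\in R$, hence $\varpi\varphi(\theta_y)\in R$. By Lemma \ref{Wg}$(ii)$, we have $\varpi\varphi(\theta_y)=cS(y)/\Lalg$.
\end{proof}

\section{Non-vanishing modulo $\ell$.}\label{nonvan}
\subsection{The theta factor.}
\begin{prop}\label{thetafactor}
Let $\kappa$ be large enough, and let $\chi:U\to\F^\times$ be a primitive character with $\chi(\zeta)=\zeta^{1-j}$ on $\mu_6$. Then $\dd$ does not vanish on the $\chi$-line of $\Theta_N^{\mathrm{prim}}(\F)$.
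\end{prop}
\begin{proof}
Let $5^r$ be the exact power of $5$ dividing $\ell^4-1$, and suppose that $N'=N/25^r\geq j+2$. Assume that $\dd$ vanishes on the $\chi$-line. By Proposition \ref{thetaprop}$(iii)$, the map $\Phi$ commutes with $W$, so it sends the $\chi$-line to the $\chi^{\ell^2}$-line. By Proposition \ref{thetaprop}$(iv)$, it preserves the kernel of $\dd$. Hence $\dd$ vanishes on the $\chi^a$-line whenever $a$ is a power of $\ell^4$, that is, for every $a\equiv1\bmod6\cdot5^r$.

As $\chi$ is faithful on $U^1$, these $\chi^a$ are all the characters which agree with $\chi$ on $\mu_6\times U^{2\kappa-r}$. Moreover, by Proposition \ref{weil}, $\dd$ vanishes on the other eigenspaces of $\mu_6$. So $\dd$ vanishes on every vector of $\Theta_N^{\mathrm{prim}}(\F)$ on which $U^{2\kappa-r}$ acts by $\chi$. This group acts on $\theta_y$ by a character which depends only on $y\bmod5^r$. There is thus $y_0$ such that
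$$\dd(H(y_0)\theta_{5^ry})=0\quad\text{for all }y\in\cO.$$

Now the $\theta_{5^ry}$ span the image of $\Theta_{N'}(\F)$ under $\theta(z)\mapsto\theta(5^rz)$, which is the pull-back by an \'etale isogeny of $C_\F$. Since $N'\geq j+2$, the Riemann--Roch theorem provides a section in $\Theta_{N'}(\F)$ which vanishes to order exactly $j$ at any prescribed point. For a suitable point, pulling back and applying $H(y_0)$ gives a section which vanishes to order exactly $j$ at the origin. This contradicts Proposition \ref{thetaprop}$(iv)$.
\end{proof}

\subsection{The Eisenstein factor and the $5$-neighbours.}
By Proposition \ref{weil}, the sum $S(y)$ does not change if we replace $a$ by
$$a^\natural(u)=\frac16\sum_{\zeta\in\mu_6}\zeta^{1-j}a(\zeta u).$$

\begin{lem}\label{natural}
There is $c_1\in R$, and there is a modular form $\phi=\sum_{i\geq0}\phi_iq^i$ of weight $k-1$ on $\Gamma_1(3)$ with coefficients in $R$, such that:
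\begin{enumerate}
\item[$(i)$] $c_1a^\natural(u_g)=(\varpi t)^{1-k}\phi(g\omega)$ for all $\kappa$ and all primitive $g\in\mathcal G_N$;
\item[$(ii)$] $\phi_i\notin\m$ for some $i$ prime to $5$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $G_1$ and $G_2$ be the sums of the $(c\sigma+d)^{1-k}$ over $(c,d)\equiv(0,1)\bmod3$ and over $c\equiv1\bmod3$ respectively. Then $G_1=z_0f$ with $z_0=\sum_{d\equiv1\bmod3}d^{1-k}\neq0$, and $G_2$ has no constant term. By \eqref{lattice},
$$a(u)=\varpi^{1-k}z_0^{-1}\sum_{x\in\mathfrak L_u\cap(1+\delta\cO)}x^{1-k}.$$
We have $\mathfrak L_{\rho^2u}=\rho\mathfrak L_u$. So $\rho^{2(1-j)}a(\rho^2u)=\rho^{3-m}a(u)=a(u)$. We also have $\mathfrak L_{-u}=\delta\mathfrak L_u$, and $c\alpha+dt$ lies in $\delta^{-1}+\cO$ exactly when $c\equiv1\bmod3$. So $a(-u_g)=(\delta\varpi t)^{1-k}z_0^{-1}G_2(g\omega)$. Altogether
$$a^\natural(u_g)=(\varpi t)^{1-k}f^\natural(g\omega),\qquad f^\natural=\frac{G_1+(-1)^{j-1}\delta^{1-k}G_2}{2z_0}.$$
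The form $f^\natural$ has constant term $1/2$, and its coefficients lie in $K$ and have bounded denominators. Choose $c_1$ so that $\phi=c_1f^\natural$ has coefficients in $R$, not all in $\m$. Then $c_1=2\phi_0\in R$, which proves $(i)$.

Suppose that $(ii)$ fails. If $k$ is odd then, for $i\geq1$, $\phi_i$ is a fixed linear combination of
$$\sum_{d\mid i}(\rho^d+\rho^{-d})d^{k-2}\qquad\text{and}\qquad\sum_{d\mid i,\ 3\nmid i/d}d^{k-2}.$$
So $\phi_{5^ri}$ is an integral multiple of $\phi_i$ when $5\nmid i$. If $k$ is even, then
$$\phi_i=x\sum_{d\mid i}\chi_{-3}(d)d^{k-2}+y\sum_{d\mid i}\chi_{-3}(i/d)d^{k-2}$$
for some $x,y$. Take a prime $p\equiv2\bmod3$, different from $5$, which is a primitive root modulo $\ell$. Then $\phi_1=x+y$ and $\phi_p=(y-x)(p^{k-2}-1)$, so $x,y\in\m$. In both cases $\phi$ is congruent to a non-zero constant. This forces $\ell-1$ to divide $k-1$ \cite[\S4.4]{Ka}, which is impossible as $\ell>k$.
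\end{proof}

The form
$$\phi^\flat(\sigma)=\phi(\sigma)-\frac15\sum_{i\bmod5}\phi(\sigma+i/5)=\sum_{5\nmid i}\phi_iq^i$$
has weight $k-1$ on $\Gamma_1(3)\cap\Gamma_0(25)$, and we have just seen that it is non-zero modulo $\m$.

\begin{prop}\label{eisfactor}
For infinitely many $\kappa$, there is $b\in\Z$ such that $\varpi^{1-k}\phi^\flat\bigl((\omega+b)/25^\kappa\bigr)\notin\m$.
\end{prop}
\begin{proof}
Put $L_i=\Z(\omega+b)+5^i\Z$. Then $L_0,\dots,L_{2\kappa}$ is a path without backtracking in the tree of $\mathrm{PGL}_2(\Q_5)$. As $b$ varies, we obtain all such paths starting at $L_0$ whose first step avoids the neighbour $5\Z\omega+\Z$. Call these paths admissible. The point $(\omega+b)/25^\kappa$ of $X_0(75)$ is the curve $\C/L_{2\kappa}$, with the subgroup $L_{2\kappa-2}/L_{2\kappa}$ and the subgroup of order $3$ transported from $\C/L_0$. We must show that its reduction is, infinitely often, not a zero of $\phi^\flat\bmod\m$.

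If $\ell$ splits in $K$, the reduction is ordinary. By Deuring's theorem its endomorphism ring is the order of conductor $25^\kappa$. So we get infinitely many distinct points, whereas $\phi^\flat\bmod\m$ has finitely many zeros.

If $\ell$ is inert, the reduction is supersingular. The Hasse invariant has weight $\ell-1>k-1$ and simple zeros, so there is a supersingular point of $X_0(75)$ at which $\phi^\flat\bmod\m$ does not vanish. Let $\Gamma_5$ be the group of self-quasi-isogenies of the reduction of $\C/L_0$ which are isomorphisms away from $5$ and respect the subgroup of order $3$. It is the unit group of an Eichler $\Z[1/5]$-order in a definite quaternion algebra, and it acts on the tree through a cocompact lattice. By strong approximation, our supersingular point is represented by an oriented path $(x_0,x_1,x_2)$ and by all its translates under $\Gamma_5$. Also by strong approximation, $\Gamma_5$ contains an element of reduced norm $5$. So we may suppose that $x_2$ is at even distance from $L_0$.

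For a cocompact lattice, the pairs of fixed ends of hyperbolic elements are dense among all pairs of ends. Choose a hyperbolic $\gamma\in\Gamma_5$ such that the ray from $L_0$ to its attracting end is admissible, and the ray from $x_2$ to its repelling end passes through $x_1$ and $x_0$. For $i$ large and even, the path from $L_0$ to $\gamma^ix_2$ is admissible, has even length, and ends with $\gamma^i(x_0,x_1,x_2)$. Its length tends to infinity with $i$.
\end{proof}

\subsection{The convolution.}
\begin{theo}\label{nonzero}
There exist $\kappa\geq1$ and $y\in(\cO/N)^\times$ such that $S(y)\notin\m$.
\end{theo}
\begin{proof}
Take $\kappa$ for which Propositions \ref{thetafactor} and \ref{eisfactor} both hold, and suppose that $S(y)\in\m$ for all $y$. By Lemma \ref{natural} and \S\ref{ell}, the function $c_1a^\natural$ has values in $R$. Let $\bar a$ be its reduction. As $c_1\in R$, the linear form $\sum_u\bar a(u)\,\dd\circ W(u)$ vanishes on $\Theta_N^{\mathrm{prim}}(\F)$.

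Let $\chi$ be a primitive character. If $\chi(\zeta)=\zeta^{1-j}$ on $\mu_6$, then Proposition \ref{thetafactor} gives $\sum_u\bar a(u)\chi(u)=0$. Otherwise this sum vanishes because $\bar a(\zeta u)=\zeta^{j-1}\bar a(u)$. By Fourier inversion, $\bar a$ is invariant under $U^{2\kappa-1}$.

For $g=\mat1b0N$, replacing $b$ by $b+N/5$ multiplies $u_g$ by an element of $U^{2\kappa-1}$ and adds $1/5$ to $g\omega$. So $\varpi^{1-k}\phi^\flat((\omega+b)/N)\in\m$ for every $b$. This contradicts Proposition \ref{eisfactor}.
\end{proof}

\section{Applications.}\label{appl}
\subsection{The denominator of the Eisenstein series and the Eisenstein ideal.}
In a valuation ring, an element of the fraction field outside $\m$ has its inverse in $R$. So Proposition \ref{conv} and Theorem \ref{nonzero} give the following result.

\begin{cor}\label{denom}
If $cE^*\in M_{j,k}(R)$, then $c\in\Lalg R$.
\end{cor}

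\begin{proof}[Proof of Theorem \ref{thB}]
On the component of $D$ attached to $e_1$, the toric part of the semi-abelian scheme has cocharacter group $\cO e_1$. Pulling back differentials by the cocharacter $e_1$ gives maps $\mathcal U\to\cO_D$ and $\mathcal L\to\cO_D$ over $R$, and the second one is an isomorphism. Analytically they are $\xi\mapsto\xi(e_1)/2\pi i$ and $h(P,\cdot)\mapsto h(P,e_1)/2\pi i$. So $(2\pi i)^k\xi(e_1)^j/h(P,e_1)^n$ is an integral section of $\mathcal E$ on this component. Since $\Gamma[1]$ permutes the components transitively, Proposition \ref{eis} shows that the restriction of $E^*$ to $D$ is integral.

By Proposition \ref{lift}, this restriction lifts to a section $F$ of $\mathcal E$ on $\overline X$. After averaging over the $3$-group $\Gamma/\Gamma[3]$, we have $F\in M_{j,k}(R)$ and $E^*-F\in S_{j,k}$. If $T\in\mathcal H$ annihilates $S_{j,k}$, then
$$\lambda_E(T)E^*=TF\in M_{j,k}(R),$$
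and Corollary \ref{denom} concludes.
\end{proof}

\subsection{Harder's congruences.}
\begin{cor}\label{cong}
If $\Lalg\in\m$, there is an eigenform $F\in S_{j,k}$ with $\lambda_F(T)\equiv\lambda_E(T)\bmod\m$ for all $T\in\mathcal H$.
\end{cor}
\begin{proof}
Let $\mathbb T$ be the image of $\mathcal H$ in $\mathrm{End}(S_{j,k})$. It is integral and torsion-free over $R$. By Theorem \ref{thB}, the homomorphism $\lambda_E\bmod\m$ factors through $\mathbb T$. Its kernel contains a minimal prime $\mathfrak p$ of $\mathbb T$, and $\mathfrak p\cap R=0$ by flatness. As $R$ is integrally closed with fraction field $\overline\Q$, we have $\mathbb T/\mathfrak p=R$. The resulting character of $\mathbb T$ is the system of eigenvalues of a cusp form.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thA}]
Up to a unit of $R$, the number $Q(m,n)$ is the quotient of $(2\pi i)^{j+1}\Omega^{-m}L(\psi^m,n-1)$ by $\Lalg$. The numerator lies in $R$, by Lemma \ref{intL} with $w=k-2$. So if $\ell$ divides the denominator of $Q(m,n)$, then $\Lalg\in\m$ and Corollary \ref{cong} applies.

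When $m$ is even, one may prefer to define $Q(m,n)$ with the Euler factor at $\delta$ restored. The same argument then shows that the normalized value of this $L$-function at $n$ lies in $\m$. As $\Lalg$ is the product of that value with $1-(-1)^{m/2}3^{-k/2}$, the conclusion is unchanged.
\end{proof}

This Euler factor also produces congruences by itself, thanks to Lemma \ref{intL} with $w=k$.

\begin{cor}
Suppose that $k$ is even, that $\ell>\max(m,k+1)$, and that $3^{k/2}\equiv(-1)^{m/2}\bmod\ell$. Then $E$ is congruent to an eigenform of $S_{j,k}$ in the sense of Corollary \ref{cong}.
\end{cor}

For instance, this applies to $(j,k)=(3,6)$ with the split prime $13$, and to $(j,k)=(5,8)$ with the inert prime $41$.

\end{document}
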